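\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{question}[lem]{Question}
\newtheorem*{mthm*}{Main Theorem}

\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{para}[lem]{}

\newcommand{\ara}{\operatorname{ara}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\bight}{\operatorname{bight}}
\newcommand{\sdepth}{\operatorname{sdepth}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{lem}

\begin{document}

\title[Arithmetical rank and projective dimension]{Arithmetical rank and projective dimension of monomial ideals}
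\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Lyubeznik, the number of equations needed to define a squarefree monomial ideal up to radical is at least the projective dimension $p$ of its quotient ring. We prove an inequality in the opposite direction: if every generator involves at most $\delta$ variables, then $12p^2\log_2^2(2\delta p)$ homogeneous equations suffice. In particular, a Cohen--Macaulay union of coordinate subspaces of fixed codimension in $n$-space is cut out by $O(\log^2 n)$ hypersurfaces. The same method bounds the Stanley depth, and it limits how much the projective dimension and the regularity of a monomial ideal can change with the characteristic.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be a field and $S=k[x_1,\dots,x_n]$. The \emph{arithmetical rank} $\ara I$ of an ideal $I\subseteq S$ is the least number of elements that generate an ideal with the same radical as $I$. Over an algebraically closed field, it is the number of hypersurfaces needed to cut out the zero set of $I$. This number is hard to determine even when the zero set is a union of coordinate subspaces. In that case the basic lower bound is homological.

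\begin{thm}[\cite{Ly84}]\label{thm:lyubeznik}
If $I\subsetneq S$ is a squarefree monomial ideal, then $\pd_S S/I\leq\ara I$.
\end{thm}

Equality has been established for many families; see, for example, \cite{Ba,BT,Ki11,KT,KTY,SV}. These include the Cohen--Macaulay ideals of height two~\cite{Ki11} and the Gorenstein ideals of height three~\cite{KT}. Equality fails in general. Yan~\cite{Yan} showed that the ideal of the six-vertex real projective plane has arithmetical rank $4$, although it is Cohen--Macaulay of height $3$ in characteristic zero. This leaves the following problem.

\begin{question}\label{q:main}
How large can $\ara I$ be for a monomial ideal $I$ of given projective dimension? In particular, for Cohen--Macaulay monomial ideals of a fixed height $c\geq3$, can it grow like a positive power of the number of variables?
\end{question}

We first recall what the known upper bounds say about this question.

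\begin{para}
Most constructions of defining equations go back to a lemma of Schmitt and Vogel~\cite{SV}. Gr\"abe~\cite{Gr} proved that $\ara I\leq n-e+1$ when $I$ is squarefree and $e$ is the least degree of a generator. Lyubeznik~\cite{Ly88} gave a bound, also linear in $n$, that involves the heights of the minimal primes. Kimura~\cite{Ki09} showed that the length of any Lyubeznik resolution is an upper bound; such resolutions need not be minimal. To our knowledge, no bound that is sublinear in $n$ was known even for Cohen--Macaulay ideals of height three.
\end{para}

For ideals that are not monomial, growth of this kind does occur. The next statement is a special case of a theorem of Bruns and Schw\"anzl.

\begin{thm}[\cite{BS}]\label{thm:BS}
Let $k$ be algebraically closed, and let $I$ be generated by the $(q-1)$-minors of a generic $q\times q$ matrix, where $q\geq2$. Then $\ara I=2q$.
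\end{thm}

These ideals are Cohen--Macaulay of height $4$, are generated in degree $q-1$, and involve $q^2$ variables. Our goal is to show that monomial ideals never behave in this way. All logarithms written $\log$ are to base $2$.

\begin{mthm*}
Let $I$ be a nonzero proper monomial ideal of $S$, generated by monomials that each involve at most $\delta$ variables, and set $p=\pd_S S/I$. Then
$$
\ara I\leq 12\,p^2\log^2(2\delta p).
$$
The defining equations can be chosen to be homogeneous, to have integer coefficients, and to work over every field simultaneously.
\end{mthm*}

Since $\delta,p\leq n$, the bound is at most $48p^2\log^2(2n)$. Thus the second part of Question~\ref{q:main} has a negative answer. Together with Theorem~\ref{thm:lyubeznik}, the Main Theorem also shows that the arithmetical rank and the projective dimension of a squarefree monomial ideal are polynomially related, up to logarithms of the degrees. We do not prove a bound in terms of $p$ alone, and we do not claim that the exponents are optimal; see Question~\ref{q:last}.

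The proof joins an algebraic device to a combinatorial one. The first is the use of a determinant as an additional equation, which is due to Barile~\cite{Ba}; see also Barile and Terai~\cite{BT}. The second comes from communication complexity. The greedy choice of variables in Proposition~\ref{prop:greedy} is a weighted form of an argument of Lov\'asz and Saks~\cite{LS} on the log-rank problem. Locating a vanishing variable by binary search, as we do in Theorem~\ref{thm:chain}, is the standard passage from zero-decision trees to AND-decision trees; see Knop, Lovett, McGuire and Yuan~\cite{KLMY}.\vspace{6pt}

Here is how the paper is arranged.\vspace{6pt}

Section~\ref{sec:background} fixes the notation and recalls some facts on monomial ideals. In Section~\ref{sec:gluing} we work over an arbitrary graded ring. We show that equations given on a hypersurface and on its complement can be merged at the cost of one further equation, and that a chain of $q$ such decompositions costs only about $\log q$ equations.\vspace{6pt}

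In Section~\ref{sec:weight} we attach a weight to the numerator of the multigraded Hilbert series of a squarefree monomial ideal. Theorems~\ref{thm:equations} and~\ref{thm:filtration} bound the arithmetical rank, and the heights in a prime filtration, in terms of this weight.\vspace{6pt}

Section~\ref{sec:main} contains the proof of the Main Theorem, together with applications to initial ideals, to dependence on the characteristic, and to Stanley depth. An estimate for total Betti numbers that is needed there is proved in Appendix~\ref{app}.

\section{Background and notation}\label{sec:background}

This section collects the conventions and standard facts used below. We refer to~\cite{HH,MS} for monomial ideals and their resolutions.

\begin{para}\label{para:ara}
Rings are commutative, and the zero element of a graded ring is regarded as homogeneous of every degree. Let $I$ be a homogeneous ideal of a $\Z$-graded ring $R$. We write $\ara^+I$ for the least $a\geq0$ such that there are homogeneous elements $f_1,\dots,f_a\in I$ of positive degree with $\sqrt{(f_1,\dots,f_a)}=\sqrt I$. If there is no such $a$, we set $\ara^+I=\infty$.

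Clearly $\ara I\leq\ara^+I$. Moreover, $\ara^+(IR')\leq\ara^+I$ for every degree-preserving ring homomorphism $R\to R'$.
\end{para}

\begin{para}
For a finite set $V$, let $\Z[V]$ and $k[V]$ be the standard graded polynomial rings in the variables $x_v$ with $v\in V$. For $\sigma\subseteq V$, put $x^\sigma=\prod_{v\in\sigma}x_v$. A monomial ideal is determined by the monomials that it contains, so we use the same letter for it over every coefficient ring. The ideals $0$ and $(1)$ count as squarefree monomial ideals.
\end{para}

\begin{para}\label{para:cover}
Let $I$ be a squarefree monomial ideal. A \emph{cover} of $I$ is a subset of $V$ that meets every $\sigma$ with $x^\sigma\in I$. The minimal covers correspond to the minimal primes of $I$ in $k[V]$. The \emph{big height} $\bight I$ is the largest size of a minimal cover, with the convention $\bight(1)=0$. If $I$ is proper, then localizing at a minimal prime shows that
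$$
\bight I\leq\pd k[V]/I.
$$
\end{para}

\begin{para}\label{para:betti}
Let $I$ be a nonzero proper squarefree monomial ideal of $S=k[V]$. Put $p=\pd S/I$ and $r=\reg S/I$. The multigraded Betti numbers $\beta_{i,\sigma}(S/I)$ are concentrated in squarefree multidegrees $\sigma\subseteq V$, and they vanish unless $i\leq p$ and $|\sigma|\leq i+r$. If $I$ is generated in degrees at most $\delta$, then the Taylor resolution shows that they also vanish for $|\sigma|>i\delta$. Hence
\begin{equation}\label{eq:taylor}
p+r\leq\delta p.
\end{equation}
\end{para}

\begin{para}\label{para:polar}
The polarization of a monomial ideal $I$ is a squarefree monomial ideal, in more variables, with the same graded Betti numbers as $I$ over every field. Setting the additional variables equal to $1$ turns it into $\sqrt I$. Up to a faithfully flat extension, this operation is a localization. Therefore
$$
\pd S/\sqrt I\leq\pd S/I.
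$$
\end{para}

\section{Gluing defining equations}\label{sec:gluing}

In this section $R$ is a $\Z$-graded ring and $I$ is a homogeneous ideal of $R$. We study how equations for $I$ on the pieces of a stratification can be combined into equations on all of $\operatorname{Spec}R$. The result that we need later is the following.

\begin{thm}\label{thm:chain}
Let $y_1,\dots,y_q\in R$ be homogeneous of positive degree, where $q\geq0$. Set
$$
R_i=(R/y_iR)\big[(y_1\cdots y_{i-1})^{-1}\big]\quad(1\leq i\leq q),
\qquad
R_{q+1}=R\big[(y_1\cdots y_q)^{-1}\big].
$$
If $a\geq1$ and $\ara^+(IR_i)\leq a$ for all $1\leq i\leq q+1$, then
$$
\ara^+I\leq a+\lceil\log(q+1)\rceil.
$$
\end{thm}

We prove Theorem~\ref{thm:chain} after treating the case $q=1$, where the determinant argument of~\cite{Ba,BT} enters.

\begin{lem}\label{lem:glue}
Let $y\in R$ be homogeneous of degree $\eta>0$, and let $a\geq1$. If $\ara^+(IR[y^{-1}])\leq a$ and $\ara^+(I(R/yR))\leq a$, then $\ara^+I\leq a+1$.
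\end{lem}

\begin{proof}
By clearing denominators and lifting, we find homogeneous elements $f_1,\dots,f_a$ and $g_1,\dots,g_a$ of $I$, of positive degree, such that every prime ideal $\p$ of $R$ satisfies the following:
\begin{enumerate}[\rm(i)]
\item if $y\notin\p$ and $f_1,\dots,f_a\in\p$, then $I\subseteq\p$;
\item if $y\in\p$ and $g_1,\dots,g_a\in\p$, then $I\subseteq\p$.
\end{enumerate}
Both conditions persist when the $f_i$ and $g_i$ are replaced by powers. So we may assume that all $f_i$ have degree $u\eta$ for some integer $u\geq1$.

By (i), there is an $s$ such that $g_i^s\in(f_1,\dots,f_a)R[y^{-1}]$ for all $i$. Choose exponents $e_i>s$ such that all the elements $g_i^{e_i}$ have the same degree $v\eta$, for an integer $v>u$. Put $e=v-u$. For $N$ large we have $y^Ng_i^{e_i-1}\in(f_1,\dots,f_a)$ for all $i$. Multiplying by $g_i$ gives
$$
y^Ng_i^{e_i}=\sum_{j=1}^ac_{ij}f_j\qquad\text{with }c_{ij}\in I.
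$$
Since $I$ is homogeneous, we may take every $c_{ij}$ homogeneous of degree $(N+e)\eta$.

Let $M$ be the $a\times a$ matrix $y^{N+e}\,\mathrm{Id}+(c_{ij})$, and define
$$
h_0=y\big(\det M-y^{a(N+e)}\big),
\qquad
h_i=y^ef_i+g_i^{e_i}\quad(1\leq i\leq a).
$$
These elements are homogeneous of positive degree. They lie in $I$; for $h_0$ this holds because all $c_{ij}$ lie in $I$. By construction,
\begin{equation}\label{eq:matrix}
y^N(h_1,\dots,h_a)^{\mathsf T}=M\,(f_1,\dots,f_a)^{\mathsf T}.
\end{equation}

Let $\p$ be a prime ideal containing $h_0,\dots,h_a$. If $y\in\p$, then $g_1,\dots,g_a\in\p$, so $I\subseteq\p$ by (ii). If $y\notin\p$, then $h_0\in\p$ gives $\det M\equiv y^{a(N+e)}\not\equiv0\pmod\p$. It follows from~\eqref{eq:matrix} that $f_1,\dots,f_a\in\p$, so $I\subseteq\p$ by (i). Hence $\sqrt{(h_0,\dots,h_a)}=\sqrt I$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:chain}.}
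We use induction on $q$. For $q=0$ we have $R_1=R$, and there is nothing to show. Let $q\geq1$, and put
$$
c=\lceil\log(q+1)\rceil,\qquad j=\lceil(q+1)/2\rceil,\qquad y=y_1\cdots y_j.
$$
Then $1\leq j\leq q$, and both $j$ and $q+1-j$ are at most $2^{c-1}$.

The ring $R/yR$ with the elements $y_1,\dots,y_{j-1}$ gives rise to the rings $R_1,\dots,R_j$. For the last of these, note that $y$ and $y_j$ generate the same ideal once $y_1\cdots y_{j-1}$ is inverted. The ring $R[y^{-1}]$ with the elements $y_{j+1},\dots,y_q$ gives rise to $R_{j+1},\dots,R_{q+1}$. By the induction hypothesis, the extensions of $I$ to $R/yR$ and to $R[y^{-1}]$ both satisfy $\ara^+\leq a+c-1$. Now Lemma~\ref{lem:glue} completes the proof.
\qed

\section{The weight of a squarefree monomial ideal}\label{sec:weight}

In this section we choose the elements $y_i$ of Theorem~\ref{thm:chain} among the variables, guided by the Hilbert series. The main results are Theorems~\ref{thm:equations} and~\ref{thm:filtration}. All ideals considered here are squarefree monomial ideals.

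\begin{para}\label{para:support}
Let $I\subseteq\Z[V]$. By M\"obius inversion, there are unique integers $c_\sigma(I)$, for $\sigma\subseteq V$, such that
\begin{equation}\label{eq:mobius}
\sum_{\sigma\subseteq\tau}c_\sigma(I)=
\begin{cases}
1&\text{if }x^\tau\in I\\
0&\text{if }x^\tau\notin I
\end{cases}
\end{equation}
for all $\tau\subseteq V$. The polynomial $\sum_\sigma c_\sigma(I)x^\sigma$ is the numerator of the multigraded Hilbert series of $I$. We set
$$
\cS(I)=\{\sigma\subseteq V\mid c_\sigma(I)\neq0\}.
$$
Note that $\cS(I)$ is empty precisely when $I=0$, and that $\cS((1))=\{\varnothing\}$.

If $x^\tau\notin I$, then the right-hand side of~\eqref{eq:mobius} vanishes on all subsets of $\tau$, and so $c_\tau(I)=0$. Thus \emph{every cover of $I$ meets every member of $\cS(I)$}.
\end{para}

\begin{para}\label{para:restrict}
For $v\in V$, let $I_{v=0}$ and $I_{v=1}$ be the images of $I$ in $\Z[V\smallsetminus\{v\}]$ under $x_v\mapsto0$ and $x_v\mapsto1$, respectively. For $\tau\subseteq V\smallsetminus\{v\}$ we have
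$$
x^\tau\in I_{v=0}\iff x^\tau\in I,
\qquad
x^\tau\in I_{v=1}\iff x^{\tau\cup\{v\}}\in I.
$$
In particular, $I_{v=0}$ is proper if $I$ is proper, and $I_{v=1}$ is nonzero if $I$ is nonzero. Comparing with~\eqref{eq:mobius}, we obtain
\begin{equation}\label{eq:coeff}
c_\sigma(I_{v=0})=c_\sigma(I),
\qquad
c_\sigma(I_{v=1})=c_\sigma(I)+c_{\sigma\cup\{v\}}(I)
\end{equation}
for all $\sigma\subseteq V\smallsetminus\{v\}$.
\end{para}

\begin{para}\label{para:weight}
Fix integers $h,t\geq1$ for the rest of this section. We call $I$ \emph{$(h,t)$-bounded} if $\bight I\leq h$ and $|\sigma|\leq t$ for all $\sigma\in\cS(I)$. The \emph{weight} of $I$ is
$$
w(I)=\sum_{\sigma\in\cS(I)}\Big(1+\frac1t\Big)^{|\sigma|}.
$$
We have $w(0)=0$ and $w((1))=1$, and every nonzero ideal has weight at least $1$. If $I$ is $(h,t)$-bounded, then $w(I)\leq\mathrm e\,|\cS(I)|$, where $\mathrm e$ is the base of the natural logarithm.
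\end{para}

\begin{lem}\label{lem:stable}
If $I$ is $(h,t)$-bounded, then so are $I_{v=0}$ and $I_{v=1}$, for every $v\in V$.
\end{lem}

\begin{proof}
The condition on $|\sigma|$ is inherited by~\eqref{eq:coeff}. The covers of $I_{v=1}$ are exactly the covers of $I$ that avoid $v$. Hence a minimal cover of $I_{v=1}$ is a minimal cover of $I$.

Next let $C$ be a minimal cover of $I_{v=0}$. Then $C\cup\{v\}$ is a cover of $I$, so it contains a minimal cover $C'$ of $I$. The set $C'\smallsetminus\{v\}$ is a cover of $I_{v=0}$ contained in $C$, and therefore equals $C$. Thus $|C|\leq|C'|\leq h$.
\end{proof}

The following proposition provides the variables on which we split.

\begin{prop}\label{prop:greedy}
If $I$ is nonzero, proper and $(h,t)$-bounded, then there is a $v\in V$ such that
$$
w(I_{v=0})\leq\Big(1-\frac1h\Big)w(I)
\qquad\text{and}\qquad
w(I_{v=1})\leq\Big(1-\frac1{h(t+1)}\Big)w(I).
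$$
\end{prop}

\begin{proof}
For $v\in V$, let $w_v$ be the part of the sum $w(I)$ that comes from the sets $\sigma$ containing $v$. Let $C$ be a minimal cover of $I$. By~\ref{para:support} we have $\sum_{v\in C}w_v\geq w(I)$. Since $|C|\leq h$, some $v\in C$ satisfies $w_v\geq w(I)/h$. From~\eqref{eq:coeff} we get
$$
w(I_{v=0})=w(I)-w_v
$$
and
$$
w(I_{v=1})\leq\big(w(I)-w_v\big)+\frac{t}{t+1}\,w_v=w(I)-\frac{w_v}{t+1}.
$$
Both inequalities follow.
\end{proof}

\begin{thm}\label{thm:equations}
Let $I\subseteq\Z[V]$ be nonzero, proper and $(h,t)$-bounded. Let $\ell$ be a real number with $\ell\geq\ln w(I)$, and set
$$
z=\lfloor h\ell\rfloor+1,\qquad m=\big\lceil\log\big(h(t+1)\ell+1\big)\big\rceil.
$$
Then $\ara^+I\leq1+zm$.
\end{thm}

\begin{proof}
We prove the following claim by induction on $j\geq0$: if $J$ is a proper $(h,t)$-bounded ideal, in any finite set of variables, with $w(J)\leq\mathrm e^{\ell}$ and $w(J)<\mathrm e^{j/h}$, then $\ara^+J\leq1+jm$. The theorem is the case $J=I$ and $j=z$.

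The claim is clear for $J=0$, and this is the only possibility when $j=0$. So let $J\neq0$ and $j\geq1$, and let $R$ be the ambient polynomial ring over $\Z$.

Put $J_0=J$. As long as $J_{i-1}\neq(1)$, apply Proposition~\ref{prop:greedy} to $J_{i-1}$, call the resulting element $v_i$, and set
$$
J_i=(J_{i-1})_{v_i=1},\qquad J_i'=(J_{i-1})_{v_i=0}.
$$
By~\ref{para:restrict} and Lemma~\ref{lem:stable}, each $J_i$ is nonzero, each $J_i'$ is proper, and all of these ideals are $(h,t)$-bounded. One variable is lost at each step, so the process ends with $J_q=(1)$ for some $q\geq1$. We have
$$
1=w(J_q)\leq\Big(1-\frac1{h(t+1)}\Big)^qw(J)\leq\exp\Big(\ell-\frac q{h(t+1)}\Big).
$$
Hence $q\leq h(t+1)\ell$, and so $\lceil\log(q+1)\rceil\leq m$.

The weights of the $J_i$ decrease, which gives
$$
w(J_i')\leq\Big(1-\frac1h\Big)w(J)<\mathrm e^{(j-1)/h}
$$
and $w(J_i')\leq\mathrm e^\ell$. By the induction hypothesis, $\ara^+J_i'\leq1+(j-1)m$ for all $i$.

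Now form the rings $R_1,\dots,R_{q+1}$ of Theorem~\ref{thm:chain} with $y_i=x_{v_i}$. For $i\leq q$, the variables $x_{v_1},\dots,x_{v_{i-1}}$ are units in $R_i$ and $x_{v_i}$ is zero. Thus $JR_i=J_i'R_i$, and~\ref{para:ara} yields
$$
\ara^+(JR_i)\leq1+(j-1)m.
$$
The ideal $JR_{q+1}=J_qR_{q+1}$ is the unit ideal. It is generated by the element $y_1\cdots y_q$ of positive degree, so $\ara^+(JR_{q+1})\leq1$. Theorem~\ref{thm:chain} now gives $\ara^+J\leq1+(j-1)m+m$, as claimed.
\end{proof}

If we only ask for a filtration instead of equations, then the factor $m$ disappears.

\begin{thm}\label{thm:filtration}
Let $I$ and $z$ be as in Theorem~\ref{thm:equations}, and let $K$ be any field. Then $K[V]/I$ has a finite filtration by multigraded submodules in which each factor is a shift of a module $K[V]/(x_v\mid v\in C)$ with $|C|\leq z$. In particular, $\pd K[V]/I\leq z$.
\end{thm}

\begin{proof}
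We show by induction on $|V|$ that, for every $j\geq0$ and every $(h,t)$-bounded ideal $J$ with $w(J)<\mathrm e^{j/h}$, the module $K[V]/J$ has such a filtration with $|C|\leq j$. This is clear for $J=0$ and for $J=(1)$, which covers the case $V=\varnothing$.

In the remaining cases $w(J)\geq1$, so $j\geq1$. Choose $v$ as in Proposition~\ref{prop:greedy}, and put $V'=V\smallsetminus\{v\}$. Since $(J:x_v)=J_{v=1}K[V]$, there is an exact sequence
$$
0\longrightarrow\big(K[V']/J_{v=1}\big)[x_v]\xrightarrow{\ x_v\ }K[V]/J\longrightarrow K[V']/J_{v=0}\longrightarrow0.
$$
We have $w(J_{v=1})<\mathrm e^{j/h}$ and $w(J_{v=0})<\mathrm e^{(j-1)/h}$. By the induction hypothesis, the left-hand term has a filtration with $|C|\leq j$. The right-hand term has one over $K[V']$ with $|C|\leq j-1$, and viewing it over $K[V]$ adds $v$ to each set $C$. Splicing the two filtrations proves the claim.

The last assertion holds because $K[V]/(x_v\mid v\in C)$ has projective dimension $|C|$.
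\end{proof}

\section{Arithmetical rank}\label{sec:main}

We now compare the weight with the minimal free resolution. The outcome is Theorem~\ref{thm:main}, from which we deduce the Main Theorem and several applications.

\begin{thm}\label{thm:main}
Let $I$ be a nonzero proper squarefree monomial ideal of $S=k[V]$. Set $p=\pd S/I$, $r=\reg S/I$ and $d=p+r$. Then the following hold.
\begin{enumerate}[\rm(a)]
\item\label{main:a} As an ideal of $\Z[V]$, the ideal $I$ satisfies $\ara^+I\leq12p^2\log^2(2d)$.
\item\label{main:b} For every field $K$, the module $K[V]/I$ has a filtration as in Theorem~\ref{thm:filtration} with $|C|\leq3p^2\log(2d)$.
\end{enumerate}
\end{thm}

One lemma is needed before the proof.

\begin{lem}\label{lem:size}
In the setting of Theorem~\ref{thm:main}, the ideal $I$ is $(p,d)$-bounded, and its weight for $t=d$ satisfies $\ln w(I)\leq1+p\ln(2d)$.
\end{lem}

\begin{proof}
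We have $\bight I\leq p$ by~\ref{para:cover}. Take the strand of the minimal free resolution of $I$ in a squarefree multidegree $\tau$, and compute its Euler characteristic. Comparison with~\eqref{eq:mobius} gives
$$
c_\sigma(I)=\sum_{i\geq1}(-1)^{i-1}\beta_{i,\sigma}(S/I).
$$
Hence each $\sigma\in\cS(I)$ is the multidegree of a nonzero Betti number of $S/I$. By~\ref{para:betti} we get $|\sigma|\leq d$, and by Proposition~\ref{prop:betti} we get
$$
|\cS(I)|\leq2^p\binom dp\leq(2d)^p.
$$
The bound on the weight follows from~\ref{para:weight}.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:main}.}
By Lemma~\ref{lem:size}, we may apply Theorems~\ref{thm:equations} and~\ref{thm:filtration} with
$$
h=p,\qquad t=d,\qquad\ell=1+p\ln(2d).
$$
Put $u=\log(2d)$, and note that $u\geq1$ and $1\leq p\leq d$. We have
$$
z\leq1+p+p^2u\ln2\leq(2+\ln2)\,p^2u<3p^2u,
$$
which proves~\eqref{main:b}.

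Since $\ln(2d)\leq d$, we have $\ell\leq1+d^2\leq2d^2$. Also $h(t+1)\leq2d^2$. Therefore
$$
m\leq\lceil\log(4d^4+1)\rceil\leq\lceil3+4\log d\rceil\leq4u.
$$
It follows that
$$
\ara^+I\leq1+zm\leq1+4(2+\ln2)\,p^2u^2\leq12p^2u^2,
$$
which is~\eqref{main:a}.
\qed\vspace{6pt}

\noindent\emph{Proof of the Main Theorem.}
The ideal $\sqrt I$ is squarefree and is generated in degrees at most $\delta$. Let $p'$ and $r'$ be the projective dimension and the regularity of $S/\sqrt I$. By~\ref{para:polar} and~\eqref{eq:taylor},
$$
p'\leq p\qquad\text{and}\qquad p'+r'\leq\delta p'\leq\delta p.
$$
Theorem~\ref{thm:main}\eqref{main:a} provides at most $12p^2\log^2(2\delta p)$ homogeneous polynomials with integer coefficients that generate $\sqrt I$ up to radical in $\Z[x_1,\dots,x_n]$. By~\ref{para:ara}, their images do the same over every field.
\qed\vspace{6pt}

The first consequence is the case singled out in Question~\ref{q:main}.

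\begin{cor}\label{cor:CM}
Let $I\subseteq k[x_1,\dots,x_n]$ be a monomial ideal of height $c\geq1$ whose quotient ring is Cohen--Macaulay over at least one field. Then
$$
c\leq\ara I\leq48\,c^2\log^2(2n).
$$
\end{cor}

\begin{proof}
The lower bound is Krull's height theorem. Over a field where the quotient is Cohen--Macaulay we have $p=c$. Apply the Main Theorem over that field, and use $2\delta p\leq(2n)^2$.
\end{proof}

\begin{ex}
Let $I$ be the ideal of Theorem~\ref{thm:BS}, with $q\geq2$, and let $J$ be its initial ideal for a diagonal term order. Then $J$ is squarefree, is generated in degree $q-1$, and is Cohen--Macaulay of height $4$; see~\cite{HT,St}. Consequently,
$$
\ara I=2q,\qquad\text{while}\qquad\ara J\leq192\log^2(8q).
$$
So a squarefree Gr\"obner degeneration can lower the arithmetical rank from linear to polylogarithmic in $q$, while the projective dimension stays equal to $4$.
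\end{ex}

Betti numbers of monomial ideals depend on the characteristic, and various aspects of this dependence are studied in~\cite{BMSW,BEY,DK}. The next result limits its effect on the length and the height of the Betti table, independently of the number of variables.

\begin{cor}\label{cor:char}
Let $I$ be a nonzero proper monomial ideal. Let $p$ and $r$ be the projective dimension and the regularity of $k[V]/I$. Then, for every field $K$,
$$
\pd K[V]/I\leq3p^2\log(2p+2r),
\qquad
1+\reg K[V]/I\leq3(r+1)^2\log(2p+2r).
$$
\end{cor}

\begin{proof}
By~\ref{para:polar} we may assume that $I$ is squarefree. The first inequality then follows from Theorem~\ref{thm:main}\eqref{main:b}.

Let $I^\vee$ be the Alexander dual of $I$. Terai's theorem~\cite{Te} states that $\pd K[V]/I^\vee=1+\reg K[V]/I$ over every field $K$, and likewise with $I$ and $I^\vee$ interchanged. Hence $k[V]/I^\vee$ has projective dimension $r+1$ and regularity $p-1$. The second inequality is the first one applied to $I^\vee$.
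\end{proof}

Recall that $\sdepth S/I$ is the largest integer $s$ such that $S/I$ is a finite direct sum, as a multigraded vector space, of free modules $f\,k[Z]$ with $f$ multihomogeneous and $Z$ a set of at least $s$ variables. Stanley conjectured that $\sdepth S/I\geq n-\pd S/I$, and this was disproved by Duval, Goeckner, Klivans and Martin~\cite{DGKM}. A weaker inequality always holds.

\begin{cor}\label{cor:stanley}
In the setting of Theorem~\ref{thm:main}, with $n=|V|$, we have
$$
\sdepth S/I\geq n-3p^2\log(2p+2r).
$$
\end{cor}

\begin{proof}
Lift a generator of each factor of the filtration in Theorem~\ref{thm:main}\eqref{main:b} to a multihomogeneous element $f$ of $S/I$. The spaces $f\,k[V\smallsetminus C]$ obtained in this way form a decomposition of the required kind.
\end{proof}

In our proof, the degrees of the generators enter through the number of terms of the Hilbert series and through the length of the chains in Theorem~\ref{thm:chain}. We do not know whether this dependence can be removed, and we close by recording the question.

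\begin{question}\label{q:last}
Is there a function $F$ such that $\ara I\leq F(\pd_SS/I)$ for all monomial ideals $I$, in any number of variables?
\end{question}

\appendix

\section{A bound for the total Betti number}\label{app}

For the reader's convenience, we prove the elementary estimate used in Lemma~\ref{lem:size}. It holds for all homogeneous ideals.

\begin{prop}\label{prop:betti}
Let $I$ be a proper homogeneous ideal of $S=k[x_1,\dots,x_n]$, and set $p=\pd S/I$ and $r=\reg S/I$. Then
$$
\sum_{i\geq0}\dim_k\Tor_i^S(S/I,k)\leq2^p\binom{p+r}p.
$$
\end{prop}

\begin{proof}
Betti numbers do not change under field extension, so we may assume that $k$ is infinite. By the Auslander--Buchsbaum formula, $S/I$ has depth $n-p$. Hence there are $n-p$ linear forms that form a regular sequence on $S/I$. They are linearly independent, so they form a regular sequence on $S$ as well.

Let $\overline S$ and $A$ be the quotients of $S$ and $S/I$ by these forms. Then $\overline S$ is a polynomial ring in $p$ variables, and
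$$
\Tor_i^S(S/I,k)_j\cong\Tor_i^{\overline S}(A,k)_j.
$$
Computing the right-hand side with the Koszul complex, we see that it is a subquotient of $\bigwedge^ik^p\otimes_kA_{j-i}$. It vanishes for $j-i>r$. Therefore the total Betti number is at most
$$
\sum_{i=0}^p\binom pi\cdot\sum_{e=0}^r\dim_k\overline S_e=2^p\binom{p+r}p.\qedhere
$$
\end{proof}

\end{document}
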